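\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\dtv}{d_{\mathsf{TV}}}
\newcommand{\dkl}{d_{\mathsf{KL}}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\Supp}{\mathrm{Supp}}
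\newcommand{\GHZ}{\mathsf{GHZ}}
\newcommand{\Real}{\mathsf{real}}
\newcommand{\Sim}{\mathsf{sim}}
\newcommand{\Hyb}{\mathsf{H}}
\newcommand{\textdef}[1]{\textnormal{\textsf{#1}}}

\title{A Threshold Parallel Repetition Theorem for the GHZ Game\\ and for All Multi-Player Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that when the GHZ game is repeated $n$ times in parallel, the players win a $3/4+\epsilon$ fraction of the repetitions with probability at most $\exp(-\Omega(\epsilon^{O(1)} n))$. Exponential bounds were known for the probability of winning all repetitions. At the threshold $3/4+\epsilon$, the best bound was $\exp(-n^{c(\epsilon)})$, due to Liu, Lovett and Mittal.

The proof works for every game, with any number of players. If a game has value $v$, answer set $\cY$ and $m$ possible question tuples, then a $v+\epsilon$ fraction of the repetitions is won with probability at most $\exp(-(\epsilon/(2\log_2|\cY|))^{C}n)$, where $C$ depends only on $m$. This strengthens the recent exponential parallel repetition theorem for multi-player games to a concentration bound. The proof is self-contained and uses no Ramsey theory.

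For two players, Raz's theorem gives a rate proportional to $1/\log|\cY|$. We show that this fails already for three players with one-bit questions, and that the exponent $C$ must tend to infinity with $m$.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

A $k$-player game is played by a referee and $k$ cooperating players who cannot talk to one another. The referee draws a tuple of questions from a known distribution $Q$, hands one question to each player, and applies a fixed predicate to the questions and the answers. The \textdef{value} $v(\cG)$ of a game $\cG$ is the largest probability with which the players can make the referee accept. We write $\cY$ for the set of answer tuples.

In the \textdef{parallel repetition} $\cG^n$, the referee draws $n$ independent question tuples, and each player sees all $n$ of their own questions before answering. A parallel repetition theorem bounds the probability $v(\cG^n)$ of winning in every coordinate. A \textdef{threshold} theorem, or concentration bound, bounds the probability of winning in at least $(v(\cG)+\epsilon)n$ coordinates. The second kind of theorem implies the first. It is also the kind one needs when honest players sometimes lose, as they do in any physical test of entanglement.

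For two players, both probabilities decay exponentially, at a rate proportional to $1/\log|\cY|$~\cite{Raz98,Hol09,Rao11}. For more players, the only general bound for three decades was the inverse Ackermann bound of Verbitsky~\cite{Ver96}. This year, Braverman and Minzer~\cite{BM26} proved exponential decay of $v(\cG^n)$ for all XOR games, and Gemini~\cite{Gem26} proved it for all games; see the exposition of Mittal~\cite{Mit26}. The argument presented there finds one question tuple, in a game with many cloned players, on which some clone must lose. It does not give the threshold $v(\cG)+\epsilon$. Table~\ref{table:known} summarizes the situation.

\begin{table}[h]
\centering
\begin{tabular}{r|cc}
 & Winning all coordinates & Winning a $v(\cG)+\epsilon$ fraction\\ \hline
Two-player games & $\exp(-\Omega(n))$~\cite{Raz98} & $\exp(-\Omega(n))$~\cite{Rao11}\\
The GHZ game & $\exp(-\Omega(n))$~\cite{BKM23} & $\exp(-n^{c(\epsilon)})$~\cite{LLM26}\\
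All games & $\exp(-\Omega(n))$~\cite{Gem26} & no bound known to us\\ \hline
All games (this work) & \multicolumn{2}{c}{$\exp\big(-(\epsilon/(2\log_2|\cY|))^{C}\, n\big)$}
\end{tabular}
\caption{Bounds for a fixed game of value less than $1$. In the last row, $C$ depends only on the size of the support of $Q$, and for winning all coordinates one takes $\epsilon=1-v(\cG)$.}
\label{table:known}
\end{table}

\subsection{The GHZ Game}

In the GHZ game $\cG_{\GHZ}$, three players receive bits $x_1,x_2,x_3$ that are uniformly random subject to having even parity. They answer with bits whose parity must equal $x_1\lor x_2\lor x_3$. The value of the game is $3/4$, although entangled players can always win. Dinur, Harsha, Venkat and Yuen~\cite{DHVY17} proposed it as the test case for multi-player parallel repetition.

Holmgren and Raz~\cite{HR20} proved that $v(\cG_{\GHZ}^n)\le n^{-\Omega(1)}$, and a simpler proof followed~\cite{GHMRZ21}. Braverman, Khot and Minzer~\cite{BKM23} improved the bound to $2^{-\Omega(n)}$. The constant in their exponent has lately been studied in connection with the sum-difference problem of Katz and Tao~\cite{sin26,Zon26}. Liu, Lovett and Mittal~\cite{LLM26} proved the stretched exponential concentration bound in Table~\ref{table:known}.

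We prove a concentration bound of $\exp(-\Omega(\epsilon^{98}n))$ (Corollary~\ref{cor:ghz}).

\subsection{General Games}

Our main result, Theorem~\ref{thm:main}, is the last row of Table~\ref{table:known}, with $C=O(m4^m)$ when $Q$ is supported on $m$ question tuples. It needs no hypothesis on the question distribution, the predicate or the number of players.

One would hope to match the two-player theorem, by proving a rate of $\Omega(1/\log|\cY|)$ for each fixed $Q$ and $\epsilon$. Theorem~\ref{thm:lower} shows that this is impossible. For three players whose questions are uniform on $\{100,010,001\}$, the rate can be as small as $(\log|\cY|)^{-2+o(1)}$. On a support of size $2^{r-1}+1$, it can be as small as $(\log|\cY|)^{-r+o(1)}$. So the worst-case rate is a power of $1/\log|\cY|$, and the power necessarily grows with the support.

We do not find the best exponents. Our bounds on $C$ are $\Omega(\log m)$ and $2^{O(m)}$. For the GHZ game, independent play shows that $98$ cannot be replaced by anything below $2$, and we do not know whether $2$ is correct. We also do not improve the numerical constant in the known bounds on $v(\cG_{\GHZ}^n)$ itself.

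We know~\cite{Gem26} through the exposition~\cite{Mit26}. The exposition reports that the original has a second proof with better constants, and that some dependence on the number of questions is necessary for $k\ge4$. It states neither those constants nor a threshold theorem, and we make no comparison with those constants.

\section{Technical Overview}

Let $P=Q^n$, let $E$ be any event with $P(E)=\exp(-\Delta)$, and let $\tP=P|E$. We show that if $\Delta$ is a small enough multiple of $n$, then under $\tP$ the questions and answers in a typical coordinate are distributed almost as in one play of the game with shared randomness. Taking $E$ to be the event that many coordinates are won gives the theorem. For comparison, \cite{HR20} finds a hard coordinate of the GHZ game when $E$ is a product event and $\Delta=O(\log n)$.

The proof has three steps.
\begin{enumerate}
\item We replace the players by \emph{observers}, one for each subset $e$ of the support $\Omega$ of $Q$. Observer $e$ sees all the question tuples, except that it cannot tell the elements of $e$ apart.
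\item We show that an observer $e$ can be removed, at the price of longer answers from observers indexed by strict supersets of $e$. The price is polynomial in all parameters.
\item We repeat until only the observer $\Omega$ is left. This observer sees nothing, so there is nothing more to prove.
\end{enumerate}

\paragraph{Clones Can Replace an Observer}
Sample $X$ from $\tP$. A \emph{clone} of $X$ is a fresh sample from $\tP$ that looks the same as $X$ to observer $e$. Suppose that for each $r\in e$ we have $N$ clones whose $i^{th}$ coordinate is $r$, and that we are told what the \emph{other} observers answer on these clones. If $N$ is large compared with the length of $e$'s answer, then this information explains nearly all the correlation between $e$'s answer and the other answers on $X$. So $e$'s answer can be simulated from it.

\paragraph{Local Embedding of Clones}
Let $Z$ be a clone, and let $I$ be a set of coordinates on which $Z$ is obtained from $X$ by replacing every symbol of $e$ by $r$. Make everything outside $I$ public. If $h$ is another observer and $r\in h$, then what $h$ sees of $Z$ inside $I$ is exactly what $e\cup h$ sees of $X$ inside $I$. Hence the answers that we need for the simulation can be supplied by observers with larger index sets.

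\paragraph{Keeping Many Coordinates}
For $N$ independent clones, only an $\exp(-\Omega(N))$ fraction of the coordinates would have the required form in all of them. To avoid this loss, we make all the clones for a given $r$ agree on a block $J$ that contains about a $1/M$ fraction of the coordinates. For a suitable block, and $M$ only polynomially large, this agreement has almost no effect on the clones' answers.

\paragraph{Origins of the Ideas}
Cloning is the main tool of~\cite{BM26,Gem26}. Functions that cannot tell certain symbols apart, and the substitution of one symbol for another on a random set of coordinates, come from proofs of the density Hales--Jewett theorem~\cite{FK91,Pol12}. The induction over upward-closed families follows the pattern of Tao~\cite{Tao08} and Austin~\cite{Aus11}. Lemma~\ref{lemma:definetti} is the conditioning argument of~\cite{RT12,BH13}. Our scenarios are contextuality scenarios in the sense of~\cite{AB11}. The lower bound combines the sphere constructions of Behrend and Rankin~\cite{Beh46,Ran61} with the splitting of polynomials among players, as in~\cite{BGKL03}. Games built from line-free sets appear in~\cite{HHR16}, following~\cite{FV02}; there the answers describe an entire question vector.

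\section{Preliminaries}

Standard facts about entropy and divergence are collected in Appendix~\ref{sec:probability}. Superscripts index the coordinates of a repeated game, and $x^J$ is the restriction of $x$ to a set $J$ of coordinates.

\subsection{Multi-Player Games}

\begin{definition}
A \textdef{$k$-player game} is a tuple $\cG=(\cX,\cY,Q,W)$, where $\cX=\cX_1\times\dots\times\cX_k$ and $\cY=\cY_1\times\dots\times\cY_k$ are finite, $Q$ is a distribution on $\cX$, and $W:\cX\times\cY\to\{0,1\}$. A \textdef{strategy for $\cG^n$} is a map $F=F_1\times\dots\times F_k$ with $F_j:\cX_j^n\to\cY_j^n$. We write
\[
\win_F(x)=\sum_{i=1}^n W\big(x^i,F(x)^i\big),\qquad v(\cG^n)=\max_F\ \Pr_{x\gets Q^n}[\win_F(x)=n],\qquad v(\cG)=v(\cG^1).
\]
\end{definition}

\subsection{Observers and Scenarios}

Fix a set $\Omega$ of size $m$ and a distribution $Q$ on $\Omega$ with $\beta=\min_{q}Q(q)>0$. For nonempty $e\subseteq\Omega$, let $\pi_e(q)=*$ if $q\in e$ and $\pi_e(q)=q$ otherwise. We apply $\pi_e$ to strings coordinate by coordinate. If $e\subseteq g$, then $\pi_e(x)$ determines $\pi_g(x)$.

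\begin{definition}
A \textdef{scenario} $\cS$ consists of a nonempty family $\cE$ of nonempty subsets of $\Omega$ that is closed under taking supersets, and a finite nonempty alphabet $\cA_e$ for each $e\in\cE$. The members of $\cE$ are called \textdef{observers}. An \textdef{$n$-fold strategy} for $\cS$ is a collection of functions $f_e^i:\Omega^n\to\cA_e$, for $e\in\cE$ and $i\in[n]$, such that $f_e^i(x)$ depends only on $\pi_e(x)$.
\end{definition}

On question $q$, only the answers of the observers that contain $q$ are recorded.

\begin{definition}
A \textdef{transcript} is a pair $(q,(a_e)_{e\ni q})$ with $q\in\Omega$ and $a_e\in\cA_e$. The $i^{th}$ transcript of a strategy $f$ on input $x$ is $T^i(x)=(x^i,(f^i_e(x))_{e\ni x^i})$.

A distribution on transcripts is \textdef{classical} if it is the law of $(q,(a_e)_{e\ni q})$, where $q\gets Q$ and $(a_e)_{e\in\cE}$ is a random assignment independent of $q$. For any distribution $D$ on transcripts, $\gap(D)$ is the total variation distance from $D$ to the nearest classical distribution.
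\end{definition}

The classical distributions form a compact convex set. Hence $\gap$ is a convex function with values in $[0,1]$.

\begin{definition}
A scenario is \textdef{$(\epsilon,K)$-stable} if for every $n$, every $n$-fold strategy and every distribution $\tP$ on $\Omega^n$,
\[
\sum_{i=1}^n\gap\big(\tP_{T^i}\big)\le\epsilon n+K\cdot\dkl(\tP\|Q^n).
\]
\end{definition}

\begin{definition}
Let $\cG$ be a game and $\Omega=\Supp(Q)$. A \textdef{cell} of player $j$ is a nonempty set of the form $\{q\in\Omega:q_j=u\}$. In the \textdef{scenario of $\cG$}, the observers are the subsets of $\Omega$ that contain a cell of some player, and $\cA_e$ is the product of the sets $\cY_j$ over the players $j$ of which $e$ is a cell. An empty product is a one-element set.
\end{definition}

\section{Key Lemmas}

The first lemma reduces our task to proving stability.

\begin{lemma}\label{lemma:game}
If the scenario of $\cG$ is $(\epsilon,K)$-stable, then for every strategy $F$ for $\cG^n$ and every distribution $\tP$ on $\Supp(Q)^n$,
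\[
\E_{\tP}[\win_F]\le(v(\cG)+\epsilon)n+K\cdot\dkl(\tP\|Q^n).
\]
\end{lemma}
\begin{proof}
If $e$ is a cell of player $j$, then $\pi_e(x)$ determines all of that player's questions. So we get a strategy for the scenario by letting $f_e^i(x)$ list the $i^{th}$ answers of the players of which $e$ is a cell. Every $q$ lies in exactly one cell of each player, so $T^i(x)$ determines whether coordinate $i$ is won. An assignment $(a_e)_e$ specifies one answer for each player and each cell, and is therefore a strategy for $\cG$. Thus a classical transcript is winning with probability at most $v(\cG)$, and coordinate $i$ is won under $\tP$ with probability at most $v(\cG)+\gap(\tP_{T^i})$. Now sum over $i$.
\end{proof}

The next lemma finds blocks of coordinates that say little about the answers.

\begin{lemma}\label{lemma:blocks}
Let $X=(X^1,\dots,X^n)$, $V_0$ and $A^1,\dots,A^n$ be random variables with $H(A^i)\le S$ for all $i$, and let $M$ be a positive integer. There is a partition of $[n]$ into possibly empty sets $J_1,\dots,J_M$ such that, with $J_{<t}=J_1\cup\dots\cup J_{t-1}$,
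\[
\sum_{t=1}^M\sum_{i\in J_t}\MI\big(A^i;X^{J_t}\,\big|\,V_0,X^{J_{<t}},X^i\big)\le\frac{nS}{M}.
\]
\end{lemma}
\begin{proof}
Put each coordinate in a uniformly random block, independently. Fix $i$, and fix the induced partition $J'_1,\dots,J'_M$ of $[n]\setminus\{i\}$. The block of $i$ is still uniform. By the chain rule, the expectation of the term indexed by $i$ is
\[
\frac1M\sum_{t=1}^M\MI\big(A^i;X^{J'_t}\,\big|\,V_0,X^{J'_{<t}},X^i\big)=\frac1M\,\MI\big(A^i;X\,\big|\,V_0,X^i\big)\le\frac SM.
\]
Some partition is at least as good as the average.
\end{proof}

The last lemma simulates a short answer from independent samples.

\begin{lemma}\label{lemma:definetti}
Let $V$ be a random variable and let $A$ be a function of $V$ with $H(A)\le s$. For each $r$ in a finite set $e$, let $\theta_r(V)$ be a distribution that depends on $V$. Given $V$, sample $B_r,B_{r,1},\dots,B_{r,N}$ from $\theta_r(V)$ for each $r\in e$, all independently. Let $U=(B_{r,c})_{r\in e,c\in[N]}$.

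Then there is a randomized function $\kappa$ such that, for every $q\in e$, the laws of $(A,B_q)$ and $(\kappa(U),B_q)$ are within total variation distance $\sqrt{s/(2N)}$.
\end{lemma}
\begin{proof}
Let $U_c=(B_{r,c})_{r\in e}$. Since $\sum_{c=1}^N\MI(A;U_c|U_{<c})=\MI(A;U)\le s$, some $c$ has $\MI(A;U_c|U_{<c})\le s/N$. Let $\kappa(U)$ be a fresh sample from the conditional law of $A$ given $U_{<c}$. The triples $(A,U_{<c},B_q)$ and $(A,U_{<c},B_{q,c})$ have the same law, so $\MI(A;B_q|U_{<c})\le s/N$. This mutual information is the divergence of the law of $(A,U_{<c},B_q)$ from that of $(\kappa(U),U_{<c},B_q)$. Pinsker's inequality completes the proof.
\end{proof}

\section{Local Embedding of Clones}\label{sec:embedding}

In this section and the next, we fix a scenario $\cS=(\cE,(\cA_g)_{g\in\cE})$, an observer $e\ne\Omega$ that is minimal in $\cE$ under inclusion, and a positive integer $N$.

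\begin{definition}\label{def:reduced}
The \textdef{reduced scenario} $\cS[e,N]$ has observers $\cE\setminus\{e\}$. The alphabet of $g$ is
\[
\cA_g\times\prod_{(h,r,c)\in\Gamma_g}\cA_h,
\]
where $\Gamma_g$ is the set of triples such that $h\in\cE$ is incomparable with $e$ under inclusion, $e\cup h=g$, $r\in e\cap h$ and $c\in[N]$.
\end{definition}

Since $e$ is minimal, $\cE\setminus\{e\}$ is closed under taking supersets. If $(h,r,c)\in\Gamma_g$, then both $e$ and $h$ are proper subsets of $g$.

Fix an $n$-fold strategy $f$ for $\cS$, a distribution $\tP$ on $\Omega^n$, and disjoint sets $L,J\subseteq[n]$. Let $P=Q^n$ and $\Delta=\dkl(\tP\|P)$, and put
\[
V=(\pi_e(X),X^L),\qquad \bar p_r=\frac{Q(r)}{Q(e)}\quad(r\in e),\qquad\rho=\prod_{r\in e}\bar p_r\ge\beta^m.
\]
The \textdef{cloning experiment} is as follows. Every sample uses fresh randomness.
\begin{enumerate}
\item Sample $X\gets\tP$. This determines $V$.
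\item For each $r\in e$, sample $Y_r\in\Omega^J$ from the conditional law of $X^J$ given $V$.
\item For each $r\in e$ and $c\in[N]$, sample $Z_{r,c}\in\Omega^n$ from $\tP$, conditioned on having the same value of $V$ as $X$ and on agreeing with $Y_r$ on $J$.
\item Form a set $I\subseteq J$. A coordinate $i\in J$ with $X^i\in e$ is put in $I$ if and only if $Y_r^i=r$ for all $r\in e$. A coordinate $i\in J$ with $X^i\notin e$ is put in $I$ with probability $\rho$.
\end{enumerate}

For $i\in J$, let $w_i=\Pr[i\in I]$. Consider the transcript of $\cS[e,N]$ whose question is $X^i$ and in which observer $g$ answers
\begin{equation}\label{eq:new-answer}
\Big(f_g^i(X),\ \big(f_h^i(Z_{r,c})\big)_{(h,r,c)\in\Gamma_g}\Big).
\end{equation}
Let $D_i$ be its law conditioned on $i\in I$, and let $\gap'_i=\gap(D_i)$. If $w_i=0$, let $\gap'_i=0$.

\begin{proposition}\label{prop:embedding}
If $\cS[e,N]$ is $(\epsilon,K)$-stable, then
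\[
\sum_{i\in J}w_i\,(\gap'_i-\epsilon)\le K(1+mN)\Delta.
\]
\end{proposition}
\begin{proof}
Let $\Pi$ consist of the set $I$ and the restrictions of $X$ and of all the $Z_{r,c}$ to $[n]\setminus I$.

\begin{claim}\label{claim:local}
For each value of $\Pi$, there is an $|I|$-fold strategy for $\cS[e,N]$ whose answers on input $X^I$ are given by \eqref{eq:new-answer}.
\end{claim}
\begin{proof}
Given $\Pi$, the answer $f_g^i(X)$ is a function of $\pi_g(X^I)$. Now let $(h,r,c)\in\Gamma_g$ and $l\in I$. If $X^l\in e$, then $Z_{r,c}^l=Y_r^l=r$, which lies in $h$. If $X^l\notin e$, then $Z_{r,c}^l=X^l$, because $\pi_e(Z_{r,c})=\pi_e(X)$. In both cases,
\[
\pi_h(Z_{r,c}^l)=\pi_{e\cup h}(X^l)=\pi_g(X^l).
\]
Thus $f_h^i(Z_{r,c})$ is also a function of $\Pi$ and $\pi_g(X^I)$.
\end{proof}

\begin{claim}\label{claim:cost}
Let $\nu_\Pi$ be the conditional law of $X^I$ given $\Pi$. Then $\E\big[\dkl(\nu_\Pi\|Q^I)\big]\le(1+mN)\Delta$.
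\end{claim}
\begin{proof}
Compare the cloning experiment with the \emph{reference} experiment, in which $P$ is used in place of $\tP$ at every step. Each pair $(V,Y_r)$ is distributed as $(V,X^J)$, and the last step is the same in the two experiments. By the chain rule, the divergence between the experiments is
\[
\Delta+|e|\cdot\Big(\dkl\big(\tP_{X^J|V}\|P_{X^J|V}\big)+N\cdot\dkl\big(\tP_{X|V,X^J}\|P_{X|V,X^J}\big)\Big).
\]
The two conditional divergences add up to at most $\Delta$, again by the chain rule. So the total is at most $(1+mN)\Delta$.

In the reference experiment the coordinates are independent. Moreover, each $l\in J$ enters $I$ with probability $\rho$, whatever the value of $X^l$. So in that experiment the conditional law of $X^I$ given $\Pi$ is exactly $Q^I$. The claim follows from data processing and the chain rule, applied to $(\Pi,X^I)$.
\end{proof}

For each value of $\Pi$, apply stability to the strategy of Claim~\ref{claim:local} and the distribution $\nu_\Pi$. Writing $D_{i,\Pi}$ for the law of the $i^{th}$ transcript given $\Pi$, we get
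\[
\sum_{i\in I}\big(\gap(D_{i,\Pi})-\epsilon\big)\le K\cdot\dkl(\nu_\Pi\|Q^I).
\]
The distribution $D_i$ is the average of $D_{i,\Pi}$ conditioned on $i\in I$. Take expectations, and use the convexity of $\gap$ and Claim~\ref{claim:cost}.
\end{proof}

\section{Clones Can Replace an Observer}

We keep the notation of Section~\ref{sec:embedding}. For $i\in J$, the event $X^i\in e$ is determined by $V$. Write $p_r(V)=\tP(X^i=r\mid V)$ and $A^i=(f_g^i(X))_{g\in\cE}$, and define, under $\tP$,
\[
\eta_i=\E\Big[1_{X^i\in e}\sum_{r\in e}|p_r(V)-\bar p_r|\Big],\qquad\iota_i=\MI\big(A^i;X^J\,\big|\,V,X^i\big).
\]
By Pinsker's inequality, Jensen's inequality and Fact~\ref{fact:product},
\begin{equation}\label{eq:eta}
\sum_{i\in J}\eta_i^2\le2\Delta.
\end{equation}
Let $w(V)=\Pr[i\in I\mid V]$. This is $\prod_{r\in e}p_r(V)$ if $X^i\in e$, and $\rho$ otherwise. Two products of numbers in $[0,1]$ differ by at most the sum of the differences of their factors, so
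\begin{equation}\label{eq:w}
|w_i-\rho|\le\E|w(V)-\rho|\le\eta_i.
\end{equation}

\begin{proposition}\label{prop:replace}
If $\ln|\cA_e|\le s$, then for every $i\in J$,
\[
\gap\big(\tP_{T^i}\big)\le\gap'_i+\frac{3\eta_i}{\beta^m}+\frac1\beta\sqrt{\frac{N\iota_i}{2}}+\sqrt{\frac{s}{2N}}.
\]
\end{proposition}
\begin{proof}
If $w_i=0$, then $\eta_i\ge\rho\ge\beta^m$ and the bound is trivial. So assume that $w_i>0$.

For $r\in e$ and $z\in\Omega^n$, let
\[
b_r(z)=\big(f_h^i(z)\big)_{h\in\cE\setminus\{e\},\ h\ni r}.
\]
Let $\theta_r(V)$ be the law of $b_r(X)$ given $V$ and $X^i=r$. If $p_r(V)=0$, let $\theta_r(V)$ be the point mass at a fixed default value.

We compare four distributions on \emph{records}. When $X^i\notin e$, the record is the transcript $T^i(X)$. When $X^i\in e$, it is a tuple $(q,A,B,U)$. Unless we say otherwise, $q=X^i$, $A=f_e^i(X)$, $B=b_q(X)$ and $U=(b_r(Z_{r,c}))_{r\in e,c\in[N]}$. Note that $A$ is a function of $V$.
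\begin{itemize}
\item[$\Hyb_0$:] Run the cloning experiment conditioned on $i\in I$.
\item[$\Hyb_1$:] Sample $X\gets\tP$. If $X^i\in e$, sample each $Y_r$ from the law of $X^J$ given $V$ and $X^i=r$, and then sample the $Z_{r,c}$ as before. If $p_r(V)=0$, use the default value for the corresponding entries of $U$.
\item[$\Hyb_2$:] As in $\Hyb_1$, but sample the $(r,c)$ entry of $U$ from $\theta_r(V)$, independently for all $r$ and $c$.
\item[$\Hyb_3$:] As in $\Hyb_2$, but when $X^i\in e$, sample $q$ from $(\bar p_r)_{r\in e}$ and then $B$ from $\theta_q(V)$.
\end{itemize}

\begin{claim}\label{claim:hybrids}
We have
\[
\dtv(\Hyb_0,\Hyb_1)\le\frac{\eta_i}{\rho},\qquad\dtv(\Hyb_1,\Hyb_2)\le\frac{\eta_i}{\beta}+\frac1\beta\sqrt{\frac{N\iota_i}2},\qquad\dtv(\Hyb_2,\Hyb_3)\le\frac{\eta_i}2.
\]
\end{claim}
\begin{proof}
The distributions $\Hyb_0$ and $\Hyb_1$ agree given $V$. The law of $V$ in the first has density $w(V)/w_i$ with respect to its law in the second. By \eqref{eq:w}, their distance is at most
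\[
\frac12\E\Big|\frac{w(V)}{w_i}-1\Big|\le\frac{|\rho-w_i|}{2\rho}+\frac{\E|w(V)-\rho|}{2\rho}\le\frac{\eta_i}\rho.
\]

For the second bound, fix a value of $V$ for which $X^i\in e$. In both $\Hyb_1$ and $\Hyb_2$, the string $X$ and the $|e|$ groups of entries of $U$ are then independent. Let $\tau_r(V)\le1$ be the distance between the two laws of group $r$. Let $\iota_r(V)$ be the mutual information between $b_r(X)$ and $X^J$, given this value of $V$ and $X^i=r$; set it to $0$ if $p_r(V)=0$. In $\Hyb_1$, the $N$ entries of group $r$ are independent and identically distributed given $Y_r$. So their conditional divergence from $\theta_r(V)^N$, given $Y_r$, is $N\iota_r(V)$. Hence $\tau_r(V)\le\sqrt{N\iota_r(V)/2}$, and
\[
\beta\,\tau_r(V)\le\bar p_r\,\tau_r(V)\le|p_r(V)-\bar p_r|+p_r(V)\sqrt{N\iota_r(V)/2}.
\]
Since $b_r(X)$ is a function of $A^i$, we have $\E[1_{X^i\in e}\sum_r p_r(V)\iota_r(V)]\le\iota_i$. Sum the last display over $r$, take the expectation over $V$, and apply Jensen's inequality.

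Finally, $\Hyb_2$ and $\Hyb_3$ differ only in the law of $q$ given $V$. This gives the third bound.
\end{proof}

Apply Lemma~\ref{lemma:definetti} to the law of $V$ conditioned on $X^i\in e$, and let $\kappa$ be the resulting randomized function. (If this event has probability $0$, any $\kappa$ will do.) Define two maps from records to transcripts of $\cS$. The map $\Real$ discards $U$. The map $\Sim$ replaces $A$ by $\kappa(U)$ and then discards $U$. Both are the identity when the question is outside $e$.

In $\Hyb_3$, conditioned on $X^i\in e$, the question $q$ is independent of $(V,U)$, and $B$ is a fresh sample from $\theta_q(V)$. So the lemma gives
\[
\dtv\big(\Sim(\Hyb_3),\Real(\Hyb_3)\big)\le\sqrt{s/(2N)}.
\]
Also $\Real(\Hyb_2)=\tP_{T^i}$. Pass from $\Sim(\Hyb_0)$ to $\Sim(\Hyb_3)$, then to $\Real(\Hyb_3)$, and then to $\Real(\Hyb_2)$. By Claim~\ref{claim:hybrids},
\[
\dtv\big(\Sim(\Hyb_0),\tP_{T^i}\big)\le\frac{\eta_i}\rho+\frac{\eta_i}\beta+\eta_i+\frac1\beta\sqrt{\frac{N\iota_i}2}+\sqrt{\frac s{2N}}.
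\]
The first three terms add up to at most $3\eta_i/\beta^m$. It remains to prove the following.

\begin{claim}
$\gap(\Sim(\Hyb_0))\le\gap'_i$.
\end{claim}
\begin{proof}
Each component $f_h^i(Z_{r,c})$ of $U$ can be read from the answer \eqref{eq:new-answer} of an observer that strictly contains $e$. Indeed, $h\not\subseteq e$ because $e$ is minimal. If $h\supsetneq e$, then $f_h^i(Z_{r,c})=f_h^i(X)$, which is the first component of the answer of $h$. Otherwise $(h,r,c)\in\Gamma_{e\cup h}$. So $U=u((a'_g)_{g\supsetneq e})$ for a fixed function $u$, where $a'_g$ denotes the answer of $g$.

Define a randomized map $\Psi$ from transcripts of $\cS[e,N]$ to transcripts of $\cS$ as follows. It keeps the question $q$ and the first component of each answer. If $q\in e$, it adds the answer $\kappa(u((a'_g)_{g\supsetneq e}))$ for observer $e$. This is possible because every $g\supsetneq e$ contains $q$. By construction, $\Psi(D_i)=\Sim(\Hyb_0)$.

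The map $\Psi$ takes classical distributions to classical distributions. Indeed, given a random assignment $(a'_g)_g$, we can take first components and sample $a_e=\kappa(u((a'_g)_{g\supsetneq e}))$ before $q$ is chosen. Since $\Psi$ does not increase total variation distance, it does not increase $\gap$.
\end{proof}
This completes the proof of Proposition~\ref{prop:replace}.
\end{proof}

We now apply Propositions~\ref{prop:embedding} and~\ref{prop:replace} to each block of a partition.

\begin{proposition}\label{prop:eliminate}
Let $0<\gamma\le1$, and let $s,S\ge1$ satisfy $\ln|\cA_e|\le s$ and $\sum_{g\in\cE\setminus\{\Omega\}}\ln|\cA_g|\le S$. Put
\[
N=\Big\lceil\frac{s}{\gamma^2}\Big\rceil,\qquad M=\Big\lceil\frac{NS}{\beta^2\gamma^2}\Big\rceil.
\]
If $\cS[e,N]$ is $(\epsilon,K)$-stable, with $0\le\epsilon\le1$ and $K\ge1/\gamma$, then $\cS$ is $\big(\epsilon+3\gamma,\ 10mMN\beta^{-2m}K\big)$-stable.
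\end{proposition}
\begin{proof}
Fix $f$ and $\tP$. The answer $f_\Omega^i$ is constant, so $H(A^i)\le S$. Let $J_1,\dots,J_M$ be the partition given by Lemma~\ref{lemma:blocks} with $V_0=\pi_e(X)$. For $i\in J_t$, define $w_i$, $\gap'_i$, $\eta_i$ and $\iota_i$ using $J=J_t$ and $L=J_{<t}$. Then $\sum_i\iota_i\le nS/M$, and $\sum_i\eta_i^2\le2M\Delta$ by \eqref{eq:eta}.

Since $|\gap'_i-\epsilon|\le1$, Proposition~\ref{prop:embedding} and \eqref{eq:w} give
\[
\rho\sum_{i=1}^n(\gap'_i-\epsilon)\le MK(1+mN)\Delta+\sum_{i=1}^n\eta_i.
\]
Adding the bounds of Proposition~\ref{prop:replace}, we obtain
\[
\sum_{i=1}^n\gap\big(\tP_{T^i}\big)\le\epsilon n+\frac{MK(1+mN)\Delta}{\beta^m}+\sum_{i=1}^n\frac{4\eta_i}{\beta^m}+\frac1\beta\sum_{i=1}^n\sqrt{\frac{N\iota_i}2}+n\sqrt{\frac s{2N}}.
\]
The last term is at most $\gamma n$. By concavity, the term before it is at most $(n/\beta)\sqrt{NS/(2M)}\le\gamma n$. Since $4y\le\gamma+4y^2/\gamma$ for all real $y$, the third term is at most $\gamma n+8M\Delta/(\gamma\beta^{2m})$. As $K\ge1/\gamma$, the total coefficient of $\Delta$ is at most $10mMN\beta^{-2m}K$.
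\end{proof}

\section{Proof of Main Theorem}

We start the induction with the scenario that has a single observer.

\begin{lemma}\label{lemma:base}
A scenario whose only observer is $\Omega$ is $(\gamma,1/\gamma)$-stable for every $\gamma>0$.
\end{lemma}
\begin{proof}
All answers are constant. With $\delta_i=\dkl(\tP_{X^i}\|Q)$, we therefore have $\gap(\tP_{T^i})\le\sqrt{\delta_i/2}\le\gamma+\delta_i/\gamma$. By Fact~\ref{fact:product}, $\sum_i\delta_i\le\dkl(\tP\|Q^n)$.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $s_0\ge1$ and $0<\epsilon\le1$, and put
\[
\gamma=\frac{\epsilon}{3\cdot2^m},\qquad\Lambda=\frac{10m4^m s_0}{\beta^2\gamma^2}.
\]
Every scenario with $\ln|\cA_g|\le s_0$ for all $g$ is $(\epsilon,\Lambda^{3\cdot4^m})$-stable.
\end{proposition}
\begin{proof}
Let $\sigma_d=\Lambda^{2^d-1}$, so that $\sigma_0=1$ and $\sigma_d=\Lambda\sigma_{d-1}^2$. Remove the observers other than $\Omega$ one at a time, in order of size. When removing $e$, pass to the reduced scenario with $N=\lceil\sigma_{|e|}/\gamma^2\rceil$. There are at most $2^m-2$ steps.

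We claim that the alphabet of each observer $g$ has logarithm at most $\sigma_{|g|}$ at all times. Induct on $d=|g|$. For each pair $(e,h)$ of proper subsets of $g$, the alphabet of $g$ is enlarged at most once, namely when $e$ is removed. It then gains at most $2m\sigma_{d-1}/\gamma^2$ copies of the current alphabet of $h$. So its logarithm never exceeds
\[
s_0+4^m\cdot\frac{2m\sigma_{d-1}}{\gamma^2}\cdot\sigma_{d-1}\le\Lambda\sigma_{d-1}^2=\sigma_d.
\]

Hence Proposition~\ref{prop:eliminate} applies to each step, with $s=\sigma_{|e|}$ and $S=2^m\sigma_{m-1}$. Here $N,S\le\Lambda^{2^{m-1}}$ and $M\le\Lambda^{2^m+1}$, so
\[
10mMN\beta^{-2m}\le\Lambda^{1+(2^m+1)+2^{m-1}+m}\le\Lambda^{3\cdot2^m}.
\]
The last scenario is $(\gamma,1/\gamma)$-stable by Lemma~\ref{lemma:base}. Working backwards, each step adds $3\gamma$ to the first parameter and multiplies the second by at most $\Lambda^{3\cdot2^m}$. The first parameter stays below $\epsilon$, and the second below $\Lambda^{3\cdot4^m}$.
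\end{proof}

\begin{theorem}\label{thm:main}
For every $m\ge1$ there is a constant $C=O(m4^m)$ such that the following holds. Let $\cG=(\cX,\cY,Q,W)$ be a game with any number of players, with $|\Supp(Q)|\le m$ and $|\cY|\ge2$. Then for every $0<\epsilon\le1$, every $n$ and every strategy $F$ for $\cG^n$,
\[
\Pr_{x\gets Q^n}\big[\win_F(x)\ge(v(\cG)+\epsilon)n\big]\le\exp\left(-\Big(\frac{\epsilon}{2\log_2|\cY|}\Big)^{C}n\right).
\]
In particular, if $v(\cG)<1$, then $v(\cG^n)$ satisfies the same bound with $\epsilon=1-v(\cG)$.
\end{theorem}
\begin{proof}
Let $\ell=\log_2|\cY|$. Call a question tuple \emph{rare} if its probability is less than $\epsilon/(8m)$. The rare tuples have total probability $\zeta\le\epsilon/8$. Let $Q_0$ be $Q$ conditioned on the tuple not being rare, and let $\cG_0$ be $\cG$ with question distribution $Q_0$. Then $v(\cG_0)\le v(\cG)+\epsilon/8$. Apply Proposition~\ref{prop:stable} to the scenario of $\cG_0$, with $s_0=\ell$ and $\beta\ge\epsilon/(8m)$. It shows that this scenario is $(\epsilon/8,K)$-stable for some
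\[
K\le\big(2^{O(m)}\ell/\epsilon^4\big)^{3\cdot4^m}\le(2\ell/\epsilon)^{O(m4^m)}.
\]

Let $P=Q^n$, and let $E$ be the event in the theorem. We may assume that $P(E)=\exp(-\Delta)>0$. Put $\tP=P|E$, so that $\dkl(\tP\|P)=\Delta$. Let $R$ be the set of coordinates whose question tuple is rare. By Fact~\ref{fact:variational},
\[
\E_{\tP}|R|\le\Delta+\ln\E_P\big[\exp(|R|)\big]\le\Delta+n\ln(1+2\zeta)\le\Delta+\frac{\epsilon n}4.
\]
Now condition on $(R,X^R)$. Under $P$, the other coordinates are independent samples from $Q_0$, and $F$ induces a strategy for $\cG_0$ repeated on those coordinates. By the chain rule, the expected divergence of their conditional law under $\tP$ from their conditional law under $P$ is at most $\Delta$. So by Lemma~\ref{lemma:game}, the expected number of coordinates outside $R$ that are won under $\tP$ is at most $(v(\cG)+\epsilon/4)n+K\Delta$. Altogether,
\[
(v(\cG)+\epsilon)n\le\E_{\tP}[\win_F]\le\Big(v(\cG)+\frac\epsilon2\Big)n+(K+1)\Delta.
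\]
Hence $\Delta\ge\epsilon n/(2K+2)\ge(\epsilon/(2\ell))^{O(m4^m)}n$.
\end{proof}

\begin{corollary}\label{cor:ghz}
There is an absolute constant $c>0$ such that for every $0<\epsilon\le1/4$, every $n$ and every strategy $F$ for $\cG_{\GHZ}^n$,
\[
\Pr\big[\win_F\ge(3/4+\epsilon)n\big]\le\exp(-c\,\epsilon^{98}n).
\]
\end{corollary}
\begin{proof}
Here $m=4$ and $\beta=1/4$. The observers are $\Omega$, the four triples, and the six pairs, and only the pairs have nontrivial alphabets. Take $\gamma=\epsilon/62$, and remove the pairs and then the triples using Proposition~\ref{prop:eliminate}.

The alphabets of the pairs stay binary, so each pair is removed with $N=O(\gamma^{-2})$. The alphabet of a triple only gains copies of alphabets of pairs, and only when a pair is removed. Its logarithm is therefore $O(\gamma^{-2})$, and we can take $S=O(\gamma^{-2})$ throughout. Thus a pair has $MN=O(\gamma^{-8})$, while a triple has $N=O(\gamma^{-4})$ and $MN=O(\gamma^{-12})$.

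The scenario is therefore $(31\gamma,K)$-stable with $K=O(\gamma^{-1-6\cdot8-4\cdot12})=O(\epsilon^{-97})$. If the event in question has probability $\exp(-\Delta)$, then conditioning on it and applying Lemma~\ref{lemma:game} gives $\epsilon n/2\le K\Delta$.
\end{proof}

\section{The Exponent Must Grow}

In this section we show that the power of $\log|\cY|$ in Theorem~\ref{thm:main} cannot be bounded by an absolute constant, even for the probability of winning all coordinates.

\begin{theorem}\label{thm:lower}
Let $r\ge2$ and $m=2^{r-1}+1$. There is a distribution $Q$, uniform on $m$ question tuples, such that for every $L\ge2$ some game $\cG_L$ with question distribution $Q$ satisfies
\[
v(\cG_L)\le1-\frac1m,\qquad\log|\cY|=O_r(L\log L),\qquad v\big(\cG_L^{L^r}\big)\ge(mL)^{-2^r}.
\]
For $r=2$, there are three players and $Q$ is uniform on $\{100,010,001\}$.
\end{theorem}

Playing independently on blocks of $L^r$ coordinates gives $v(\cG_L^n)\ge\exp(-O_r(n\log L/L^r))$ whenever $L^r$ divides $n$. Letting $L\to\infty$, we conclude that Theorem~\ref{thm:main} requires $C\ge r$ for this value of $m$.

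\begin{proof}
Let $q$ be uniform on $\Omega=\{0,\dots,m-1\}$. There is one player for each nonempty $S\subseteq\Omega$ with $|S|\le2^{r-2}$. Player $S$ receives $q$ if $q\in S$, and $*$ otherwise. For $r=2$, this is the stated distribution.

\paragraph{A statistic and its shares.}
Identify the $n=L^r$ coordinates with the leaves of a complete $L$-ary tree of height $r$. For $x\in\Omega^n$, define an integer $\phi_u(x)$ at each node $u$. At a leaf $l$, it is $x^l$. At height $1$, it is the sum of the values of the children. At larger heights, it is the sum of the squares of the values of the children. The value at the root lies in $[0,(mL)^{2^r-1}]$, so some value $R$ is taken with probability at least $(mL)^{-2^r}$.

Introduce variables $t$ and $y_{l,j}$, for leaves $l$ and $j\in\Omega$. Define polynomials $\Phi_u$ by the same recursion, starting from
\[
\Phi_l=t+\sum_{j\in\Omega}(j-t)\,y_{l,j}.
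\]
Let $d_h=\max(1,2^{h-1})$. At height $h$, the polynomial $\Phi_u$ has degree at most $d_h$ in $t$, and total degree at most $d_h$ in the $y$ variables. Substituting $y_{l,j}=1_{x^l=j}$ turns $\Phi_u$ into the constant $\phi_u(x)$.

For $u$ of height $h<r$, write $\Phi_u=\sum_S\Phi_{u,S}$, where $\Phi_{u,S}$ collects the monomials in which the second indices of the $y$ variables form exactly the set $S$. Only sets with $|S|\le d_h\le2^{r-2}$ occur. The term $\Phi_{u,\emptyset}$ is a polynomial $\psi_h(t)$ that depends only on $h$. At $t=j$, the polynomial $\Phi_u$ does not involve any $y_{l,j}$, so $\Phi_{u,S}$ vanishes at every $t\in S$. In the repeated game, player $S$ knows $1_{x^l=j}$ for all $l$ and all $j\in S$. So this player can compute the polynomial in $t$ that results from substituting these values into $\Phi_{u,S}$. We call it the \emph{share} of $S$ at $u$. Its coefficients are integers of absolute value at most some $B=L^{O_r(1)}$.

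\paragraph{The game.}
An answer of player $S$ consists of a polynomial $p_{S,h,a}(t)$ for each $0\le h<r$ and $a\in[L-1]$. It must have degree at most $d_h$, have integer coefficients of absolute value at most $B$, and vanish on $S$. At height $0$, we require in addition that $p_{\{j\},0,a}=(j-t)\,b_{j,a}$ with $b_{j,a}\in\{0,1\}$, and that $p_{S,0,a}=0$ for $|S|>1$. These requirements define the answer sets, and $\log|\cY|=O_r(L\log L)$.

On question $q$, the referee ignores the players $S$ with $q\in S$, and computes
\[
z_{h,a}=\psi_h(q)+\sum_{S\not\ni q}p_{S,h,a}(q),\qquad z_1=q+\sum_a z_{0,a},\qquad z_{h+1}=z_h^2+\sum_a z_{h,a}^2\quad(1\le h<r).
\]
The referee accepts if $z_r=R$ and $\sum_{j\ne q}b_{j,a}\le1$ for every $a$.

\paragraph{The repeated game.}
In coordinate $i$, let player $S$ take $p_{S,h,a}$ to be its share at the $a^{th}$ sibling of the ancestor of $i$ of height $h$. The shares that the referee ignores vanish at $q=x^i$. So $z_{h,a}$ is the value of $\phi$ at that sibling, and $z_h$ is the value of $\phi$ at the ancestor. The condition on the bits $b_{j,a}$ always holds. Hence all $n$ coordinates are won whenever the value at the root is $R$.

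\paragraph{The single game.}
Suppose that a strategy wins on every $q$. Take each player's answer to $*$, and put $P_{h,a}=\psi_h+\sum_Sp_{S,h,a}$. This polynomial has degree at most $d_h$. Since $p_{S,h,a}$ vanishes on $S$, we have $z_{h,a}=P_{h,a}(q)$ on every question $q$. Thus $z_h=Z_h(q)$, where
\[
Z_1=t+\sum_aP_{0,a},\qquad Z_{h+1}=Z_h^2+\sum_aP_{h,a}^2.
\]
Because $m\ge3$, any two elements of $\Omega$ both differ from some $q$. So $\sum_{j\in\Omega}b_{j,a}\le1$ for every $a$. The coefficient of $t$ in $P_{0,a}$ is $1-\sum_jb_{j,a}\ge0$, and hence $Z_1$ has degree exactly $1$. A sum of squares of real polynomials is nonconstant as soon as one of them is. By induction, $Z_r$ is nonconstant and has degree at most $2^{r-1}=m-1$. But it equals $R$ at the $m$ points of $\Omega$, a contradiction. So every strategy loses on some question, and $v(\cG_L)\le1-1/m$.
\end{proof}

\appendix
\section{Probability Theory}\label{sec:probability}

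All sample spaces are finite, and entropies are in nats. We write $P_X$ for the law of $X$ under $P$, $H$ for entropy and $\MI$ for mutual information. For distributions $P$ and $P'$,
\[
\dtv(P',P)=\frac12\sum_\omega|P'(\omega)-P(\omega)|,\qquad\dkl(P'\|P)=\sum_\omega P'(\omega)\ln\frac{P'(\omega)}{P(\omega)}.
\]
The conditional divergence $\dkl(P'_{X|V}\|P_{X|V})$ is the expectation of $\dkl(P'_{X|V=v}\|P_{X|V=v})$ over $v\gets P'_V$. Note that $\dkl(P|E\,\|\,P)=\ln(1/P(E))$. The first three facts below can be found in~\cite{CT06}.

\begin{fact}[Chain Rule]
$\dkl(P'_{V,X}\|P_{V,X})=\dkl(P'_V\|P_V)+\dkl(P'_{X|V}\|P_{X|V})$. Likewise, $\MI(A;B,B'|V)=\MI(A;B|V)+\MI(A;B'|V,B)$.
\end{fact}

\begin{fact}[Data Processing]
Applying the same randomized function to two distributions increases neither their divergence nor their total variation distance.
\end{fact}

\begin{fact}[Pinsker's Inequality]
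$\dtv(P',P)\le\sqrt{\dkl(P'\|P)/2}$.
\end{fact}

\begin{fact}\label{fact:product}
Let $P$ be a product distribution on strings $X=(X^1,\dots,X^n)$, and let $V=(V^1,\dots,V^n)$, where each $V^i$ is a function of $X^i$. Then for every $P'$,
\[
\sum_{i=1}^n\dkl\big(P'_{X^i|V}\|P_{X^i|V}\big)\le\dkl(P'\|P).
\]
\end{fact}
\begin{proof}
Given $V$, the distribution $P$ is still a product. By the subadditivity of entropy, the left side is at most $\dkl(P'_{X|V}\|P_{X|V})$. Now apply the chain rule.
\end{proof}

\begin{fact}\label{fact:variational}
For every real random variable $Z$, we have $\E_{P'}[Z]\le\dkl(P'\|P)+\ln\E_P[\exp(Z)]$.
\end{fact}
\begin{proof}
The right side minus the left side is the divergence of $P'$ from the distribution proportional to $P\cdot\exp(Z)$, and so is nonnegative.
\end{proof}

\begin{thebibliography}{GHMRZ21}

\bibitem[AB11]{AB11} S.~Abramsky and A.~Brandenburger. The sheaf-theoretic structure of non-locality and contextuality. \emph{New J. Phys.}, 13:113036, 2011.

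\bibitem[Aus11]{Aus11} T.~Austin. Deducing the density Hales--Jewett theorem from an infinitary removal lemma. \emph{J. Theoret. Probab.}, 24:615--633, 2011.

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem[BGKL03]{BGKL03} L.~Babai, A.~G\'al, P.~G. Kimmel, and S.~V. Lokam. Communication complexity of simultaneous messages. \emph{SIAM J. Comput.}, 33(1):137--166, 2003.

\bibitem[BH13]{BH13} F.~G. S.~L. Brand\~ao and A.~W. Harrow. Quantum de Finetti theorems under local measurements with applications. In \emph{STOC}, 2013.

\bibitem[BKM23]{BKM23} M.~Braverman, S.~Khot, and D.~Minzer. Parallel repetition for the GHZ game: Exponential decay. In \emph{FOCS}, 2023. arXiv:2211.13741.

\bibitem[BM26]{BM26} M.~Braverman and D.~Minzer. Parallel repetition for $k$-player XOR games. arXiv:2610.30455, 2026.

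\bibitem[CT06]{CT06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[DHVY17]{DHVY17} I.~Dinur, P.~Harsha, R.~Venkat, and H.~Yuen. Multiplayer parallel repetition for expanding games. In \emph{ITCS}, 2017.

\bibitem[FK91]{FK91} H.~Furstenberg and Y.~Katznelson. A density version of the Hales--Jewett theorem. \emph{J. Anal. Math.}, 57:64--119, 1991.

\bibitem[FV02]{FV02} U.~Feige and O.~Verbitsky. Error reduction by parallel repetition---a negative result. \emph{Combinatorica}, 22(4):461--478, 2002.

\bibitem[Gem26]{Gem26} Gemini. Exponential parallel repetition for all multiplayer games. Manuscript, \url{https://github.com/google/gemini-math}, 2026.

\bibitem[GHMRZ21]{GHMRZ21} U.~Girish, J.~Holmgren, K.~Mittal, R.~Raz, and W.~Zhan. Parallel repetition for the GHZ game: A simpler proof. In \emph{APPROX/RANDOM}, 2021.

\bibitem[HHR16]{HHR16} J.~H\k{a}z{\l}a, T.~Holenstein, and A.~Rao. Forbidden subgraph bounds for parallel repetition and the density Hales--Jewett theorem. arXiv:1604.05757, 2016.

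\bibitem[Hol09]{Hol09} T.~Holenstein. Parallel repetition: Simplifications and the no-signaling case. \emph{Theory Comput.}, 5:141--172, 2009.

\bibitem[HR20]{HR20} J.~Holmgren and R.~Raz. A parallel repetition theorem for the GHZ game. arXiv:2008.05059, 2020.

\bibitem[LLM26]{LLM26} Y.~P. Liu, S.~Lovett, and K.~Mittal. Improved parallel repetition for GHZ-supported games via spreadness. In \emph{CCC}, 2026. arXiv:2602.09290.

\bibitem[Mit26]{Mit26} K.~Mittal. Exponential parallel repetition for all multiplayer games: An exposition. arXiv:2612.19512, 2026.

\bibitem[Pol12]{Pol12} D.~H.~J. Polymath. A new proof of the density Hales--Jewett theorem. \emph{Ann. of Math.}, 175(3):1283--1327, 2012.

\bibitem[Ran61]{Ran61} R.~A. Rankin. Sets of integers containing not more than a given number of terms in arithmetical progression. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 65:332--344, 1961.

\bibitem[Rao11]{Rao11} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.}, 40(6):1871--1891, 2011.

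\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem[sin26]{sin26} singletaps. A common construction for the Katz--Tao exponent and repeated GHZ. Zenodo, doi:10.5281/zenodo.25416887, 2026.

\bibitem[Tao08]{Tao08} T.~Tao. Norm convergence of multiple ergodic averages for commuting transformations. \emph{Ergodic Theory Dynam. Systems}, 28(2):657--688, 2008.

\bibitem[Ver96]{Ver96} O.~Verbitsky. Towards the parallel repetition conjecture. \emph{Theoret. Comput. Sci.}, 157(2):277--282, 1996.

\bibitem[Zon26]{Zon26} Zong. Sum-difference entropy and the classical value of repeated GHZ. arXiv:2612.32114, 2026.

\end{thebibliography}

\end{document}
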